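\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\ff}{\mathfrak f}

\begin{document}
\title{\bf Scaling limit and Hausdorff dimension of the\\ depth-first search path in critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\gamma_\delta$ be the path that randomized depth-first search finds between two boundary points in critical site percolation on the triangular lattice of mesh $\delta$. Simulations in \cite{SDL} led to the conjecture that such paths have fractal dimension $\frac43$. We prove that $\gamma_\delta$ converges in law to $\SLE_{8/3}(-\frac53;-\frac53)$. In particular, the scaling limit is conformally invariant, and its Hausdorff dimension is $\frac43$ almost surely.
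\end{abstract}

\section{Introduction}
\subsection{Introduction}

Randomized depth-first search explores a graph by moving to a uniformly chosen unvisited neighbour, and retreats by one step when there is none. When it reaches a target, the steps that have not been retracted form a simple path. We study this path when the graph is a critical percolation cluster in the plane.

Paths in a critical cluster can have different dimensions, depending on the rule that selects them. The lowest crossing has exponent $\frac43$ \cite{SW}, the shortest crossing is shorter by a power \cite{DHS}, and the backbone, which contains all simple crossings, has dimension $1.643\ldots$ \cite{NQSZ}. For an arbitrary rule, \cite{AB} gives subsequential limits of dimension greater than $1$.

Shi, Deng and Li \cite{SDL} simulated depth-first search on critical clusters. They proposed the dimension $1+g/8$, where $g$ is the Coulomb gas coupling. For percolation this is $\frac43$. (See \cite{SLD} for related simulations on random walk traces.) To our knowledge, only the general bounds above were available for this path, and the existence of a scaling limit was open.

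Let $D$ be a Jordan domain with smooth boundary and let $a,b\in\partial D$ be distinct. On the triangular lattice of mesh $\delta$, take a chordless cycle $C_\delta$ at uniform distance $O(\delta)$ from $\partial D$. Sites on $C_\delta$ are open and sites outside it are closed. Sites inside it are open independently with probability $\frac12$. We also write $a,b$ for nearest sites of $C_\delta$. Let $\gamma_\delta$ be the path from $a$ to $b$ found by randomized depth-first search on the open sites.

\begin{thm}\label{main}
As $\delta\to0$, the path $\gamma_\delta$ converges in law, for the uniform distance modulo reparametrization, to an $\SLE_{8/3}(-\frac53;-\frac53)$ curve $\eta$ in $D$ from $a$ to $b$, with one force point on each side of $a$. In particular,
\begin{equation}
\dim_{\mathrm H}(\eta)=\tfrac43\quad\text{almost surely.}
\end{equation}
\end{thm}

This establishes the conjectured dimension for the scaling limit in the case of percolation. We do not prove the corresponding estimate $\delta^{-4/3+o(1)}$ for the number of lattice steps.

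The curve $\eta$ was found by Miller, Sheffield and Werner \cite{MSW} as the interface obtained by colouring the loops of a $\CLE_6$ with independent fair signs. K\"ohler-Schindler and Lehmkuehler \cite{KSL} studied lattice interfaces for which independent colouring is part of the definition. Our contribution is to show that depth-first search produces such a colouring in the limit.

\subsection{A few words on the proof}

When the path first meets a hole of the cluster, it must leave the hole on its left or on its right. On a plane graph of degree three, each free choice is a fair coin. This is the familiar relation between kinetic walks and percolation interfaces \cite{WT}. At a vertex of higher degree the choice is biased by the local configuration. We must show that this bias is not correlated with the macroscopic picture.

We therefore reveal everything outside a shrinking box around the first contact point. The conditional expectations of the side form a bounded martingale $(Y_j)$. Suppose that the box is surrounded by a circuit which is closed except for three sites, one entrance and two exits. Then $Y_j$ is a local quantity, and reflection changes its sign.

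We show that such a junction can be inserted at a smaller scale, with a probability bounded below and with either sign of $Y$. Thus the martingale always has a fixed chance of becoming nonpositive, and a fixed chance of becoming nonnegative. Since it converges, it must vanish. The use of one opportunity at each of many scales is in the spirit of the coupling of arm events in \cite{GPS}.

The difficulty is that the contact point depends on the whole history of the search. We handle this by finding a canonical region around it which can be resampled without changing that history. Once the signs are known to be fair, we confine $\gamma_\delta$ between two finite chains of holes, as is done for coloured clusters in \cite{KSL}.

\subsection{Structure of the paper}

Section 2 collects facts on the search, on percolation and on $\CLE_6$. Section 3 constructs the region to be resampled. The fairness of the side, Theorem \ref{fair}, is proved in Section 4. We deduce Theorem \ref{main} in Section 5.

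\subsection{Notation}

We identify sites with the hexagons of the dual lattice when convenient. We write $B(x,r)$ for a ball and $A(x;r,R)$ for an annulus. A circuit in an annulus is a cycle surrounding its inner boundary. For a cycle $\lambda$, let $\overline\lambda$ be the set of sites on or inside it. For a set of sites $O$, let $\partial O$ be the set of its neighbours outside $O$. A path from $p$ to $q$ \emph{through} $Q$ has at least one intermediate site, and all its intermediate sites lie in $Q$.

A \emph{box} is a square in lattice coordinates, hence a rhombus in the plane. Reflection in its long diagonal is a symmetry of the lattice. For a box $z$, let $z^\circ$ consist of the sites whose neighbours all lie in $z$.

Put $n=\lfloor\log_2(1/\delta)\rfloor$. For $j\le n$, the boxes of \emph{level $j$} are the cells of the dyadic partition with $2^{n-j}$ sites per side. We translate all these partitions by one independent uniform vector in $\{0,\dots,2^n-1\}^2$.

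Constants $c,C$ are positive and may change from line to line. All radii and levels are chosen first, and $\delta$ is then taken small.

\section{Depth-first search and critical percolation}

This section describes the search and the holes, and states the results that we quote.

\subsection{Basic properties}

Let $\omega$ be the percolation configuration. Give every site $x$ an independent uniform ordering $\pi_x$ of its six neighbours. We call $(\omega,\pi)$ the \emph{data}.

At $x$, the search goes through the neighbours in the order $\pi_x$. It examines each neighbour not yet examined, and continues recursively from it if it is open. It stops on reaching $b$. The \emph{stack} is its current path from $a$, and $\gamma=(\gamma_0,\gamma_1,\dots)$ is the final stack. Let $E_k$ be the set of sites examined up to and including the arrival at $\gamma_k$. The following facts are immediate.

\begin{itemize}
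\item[(D1)] Every open site of $E_k$ is joined to $a$ by an open path in $E_k$. If it is not on $\gamma[0,k]$, all its neighbours are in $E_k$. The set $E_k\setminus\{\gamma_k\}$ is connected.
\item[(D2)] The history up to the arrival at a site $u$ depends only on $\omega$ on the examined set $E$ and on $\pi$ on $E\setminus\{u\}$. The search does not retreat from $u$ before visiting every site joined to $u$ by an open path avoiding $E\setminus\{u\}$.
\item[(D3)] Call a neighbour of $\gamma_k$ \emph{viable} if an open path avoiding $\gamma[0,k]$ joins it to $b$. Then $\gamma_{k+1}$ is the first viable neighbour in $\pi_{\gamma_k}$. Given $\omega$ and $\gamma[0,k]$, it is uniform among the viable neighbours.
\end{itemize}

Let $\Gamma$ be the open cluster of $C_\delta$, viewed as a plane graph. Each bounded face of $\Gamma$ other than a lattice triangle contains exactly one closed cluster adjacent to $\Gamma$. We call it a \emph{hole}. The \emph{rim} of a face is the innermost cycle of $\Gamma$ surrounding it. No open path inside a rim joins two of its sites. Hence $\gamma$ never goes inside a rim, and it meets the rim of a hole exactly when it visits a neighbour of the hole.

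Fix $w\in D$, moved by $O(\delta)$ to the centre of a lattice triangle. Let $\Lambda$ be the rim of the face containing $w$. Define
\[
S=S(w)=\begin{cases}
+1&\text{if $\gamma$ meets $\Lambda$ and has $w$ on its left},\\
-1&\text{if $\gamma$ meets $\Lambda$ and has $w$ on its right},\\
0&\text{if $\gamma$ does not meet $\Lambda$.}
\end{cases}
\]
When $S\ne0$, let $v$ be the first site of $\gamma$ on $\Lambda$. By (D1), $\Lambda\cap E_k=\emptyset$ whenever $\gamma_k$ precedes $v$.

A box is \emph{regular} if it lies strictly inside $C_\delta$ and its rhombus does not contain $w$. Such a box cannot contain $\Lambda$. The next lemma describes how $\Lambda$ responds to a local change.

\begin{lem}\label{change}
Let $z$ be a regular box and $Q\subset z$. Suppose that $p,q\in z\setminus Q$ lie on $\Lambda$, and that $\Lambda\setminus\{p,q\}$ consists of a nonempty arc $I\subset Q$ and an arc $J$ disjoint from $Q$. Assume that every open site of $\partial Q\setminus\{p,q\}$ is joined to $a$ by an open path avoiding $Q\cup\Lambda$. Assume also that one such site $u$ is adjacent to the open cluster of $I$ in $Q$.

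Let $\omega'=\omega$ off $Q$, and suppose that some $\omega'$-open cluster of $Q$ is adjacent to $u$, $p$ and $q$. Then the rim $\Lambda'$ for $\omega'$ is the innermost cycle made of $J$ and an $\omega'$-open path from $p$ to $q$ through $Q$.
\end{lem}

\begin{proof}
Let $\lambda$ be a cycle of this form with minimal interior. It differs from $\Lambda$ by a closed walk in $z$. So it surrounds $w$, and the interiors of $\lambda$ and $\Lambda$ agree outside $z$ and lie on the same side of $J$. Since $\lambda$ is joined to $a$ in $\omega'$, the cycle $\Lambda'$ lies on or inside $\lambda$. The paths from $a$ in the hypothesis avoid $\lambda$, so they lie outside it. Thus open paths in $\overline\lambda$ can enter $Q$ only from $p$ or $q$.

If $\Lambda'$ passes through $Q$, replace that passage by $I$. Otherwise leave $\Lambda'$ unchanged. The result is a cycle of $\Gamma$ surrounding $w$, so it lies on or outside $\Lambda$. It has a site outside $z$, which must therefore belong to $J$. It can leave $J$ neither inwards nor outwards. Hence $\Lambda'$ contains $J\cup\{p,q\}$.

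If $\Lambda'$ avoided $Q$, it would surround $I$, and would meet the $\omega$-open path from $a$ via $u$ to $I$. This is impossible, since that path is outside $\lambda$ up to $u$ and in $Q$ afterwards. So $\Lambda'$ has the stated form, and $\Lambda'=\lambda$.
\end{proof}

\subsection{Crossing and arm estimates}

We use the Harris and BK inequalities and the following standard facts; see \cite{Nolin}. An \emph{arm} is an open or a closed path crossing an annulus.

\begin{itemize}
\item[(P1)] The RSW estimates hold. In particular, for $r\ge\delta$, the annulus $A(x;r,R)$ contains a circuit of a given colour with probability at least $1-C(r/R)^c$. A quadrilateral of sufficiently large extremal length is crossed lengthwise by a given colour with probability at most $\frac12$, if $\delta$ is small compared with its minimal width (see the proof of \cite[Proposition 2.6]{KS}).
\item[(P2)] For $R,\theta>0$ there is $r>0$ such that, with probability at least $1-\theta$, no annulus $A(x;r,R)$ with $B(x,2R)\subset D$ has six disjoint arms. Indeed, the six-arm exponent is at least $\frac{35}{12}>2$ for every sequence of colours \cite{SW,BN}.
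\item[(P3)] The same holds for annuli centred on $\partial D$ and three disjoint arms lying strictly inside $C_\delta$. Here the boundary exponent is $2>1$; see also \cite{CN}.
\item[(P4)] The alternating four-arm probability $\alpha_4(r,R)$ is quasi-multiplicative and has exponent $\frac54$. Prescribing separated corridors for the ends of the arms changes it by a bounded factor \cite{Kesten,SW,Nolin}.
\end{itemize}

We sometimes condition on the states of certain sites. To apply (P1), we then give these sites independent \emph{auxiliary} states. A resulting circuit has the stated colour at all its unconditioned sites.

\subsection{Scaling limit of the holes}

Fix a dense sequence $(w_i)$ in $D$. Let $\ell_i^\delta$ be the outer boundary, on the hexagonal lattice, of the hole in the face containing $w_i$. This hole exists with probability tending to one. By \cite{Smirnov,CN}, these loops converge jointly in law to the loops $\ell_i$ surrounding $w_i$ in a non-nested $\CLE_6$ in $D$. The convergence includes the information of which loops coincide.

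Give the loops of the $\CLE_6$ independent fair signs. We use the following result. The interface and its law are from \cite[Theorem 7.2]{MSW}, and the approximation by finite chains is from \cite[Section 3]{KSL}.

\begin{thm}\label{cle}
The interface $\eta$ from $a$ to $b$, with positive loops on its left and negative loops on its right, is a simple curve with law $\SLE_{8/3}(-\frac53;-\frac53)$. Almost surely, every neighbourhood of $\eta$ contains a curve $\eta^+$ from $a$ to $b$ made of finitely many arcs of positive loops and of the left boundary of $D$. It also contains such a curve $\eta^-$ for the negative loops and the right boundary.
\end{thm}

The curve $\eta$ does not run along any boundary interval. Away from the boundary, its law is locally equivalent to that of $\SLE_{8/3}$. Hence $\dim_{\mathrm H}(\eta)=\frac43$ by \cite{Beffara}.

\section{The first contact with a hole}

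In this section and the next, $w$ is fixed. We first show that the geometry around $v$ is nondegenerate. We then enclose $v$ in a region with one entrance and two exits.

\subsection{Geometry near the contact point}

\begin{lem}\label{bulk}
For every $\theta>0$ there is $s>0$ such that, for small $\delta$,
\[
P\big(S\ne0,\ \dist(v,\partial D\cup\{w\})<s\big)\le\theta.
\]
\end{lem}

\begin{proof}
We may discard events of arbitrarily small probability. By (P1), a closed circuit keeps $\Gamma$ away from $w$. Also, $\Lambda$ stays at some distance $s_0$ from $a$ and $b$, since its hole provides a closed arm. If $\Lambda$ does not meet $C_\delta$, each of its sites has two open arms along $\Lambda$ and one closed arm. Then (P3) keeps $\Lambda$ away from $\partial D$.

Suppose that $\Lambda$ meets $C_\delta$. Let $\Omega$ be the component of the region between them which has $a$ on its boundary. It is bounded by an arc of $C_\delta$ and an arc $\lambda_0$ of $\Lambda$, meeting at two corners, and $v\in\lambda_0$. Fix $s_1\ll s_0$. The same three arms show that, if $v$ is close enough to $\partial D$, a subarc of $\lambda_0$ of diameter at most $s_1$ joins $v$ to a corner $x$. It remains to show that this is unlikely.

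Condition on $\Lambda$. Since it meets $C_\delta$, the interior sites outside $\overline\Lambda$ remain independent. For any $m$, if $s_1/s_0$ is small, then with high probability $A(x;s_1,s_0/2)$ contains $m$ closed circuits separated by open ones. Each contains a crosscut of $\Omega$ from $C_\delta$ to $\lambda_0$ which separates $x$ from $a$. The closed crosscuts belong to distinct holes $H_1,\dots,H_m$, whose rims meet $\Lambda$. To reach $v$, the path must pass each of these crosscuts at its end on $C_\delta$. This prescribes the side of every $H_l$: it is opposite to that of the boundary arc containing $x$.

Now condition on $\omega$, and consider the first visit of $\gamma$ to the rim of $H_l$. On the event in question, $\Lambda$ is then unvisited and can still be joined to $b$ avoiding the path so far. Whenever this holds, both neighbours along the rim of $H_l$ are viable, and they put $H_l$ on opposite sides. By (D3), the prescribed side is missed with conditional probability at least $\frac16$. A site is adjacent to at most three holes, so all prescriptions are met with probability at most $(5/6)^{m/3}$.
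\end{proof}

\begin{lem}\label{generic}
For every $\theta>0$ and all small $R>0$ there is $r>0$ with the following property. For small $\delta$, with probability at least $1-\theta$, either $S=0$ or the following hold.
\begin{itemize}
\item[(N1)] Between its first entrance into $B(v,r)$ and its arrival at $v$, the path $\gamma$ stays in $B(v,R)$. The set $\Lambda\cap B(v,r)$ lies in the arc of $\Lambda\cap B(v,R)$ containing $v$.
\item[(N2)] Only one open cluster of $B(v,R)$ crosses $A(v;r,R)$.
\item[(N3)] No open path strictly inside $\Lambda$ crosses $A(v;r,R)$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{bulk} we may assume that $B(v,2R)\subset D\setminus\{w\}$. There are four disjoint arms at $v$: the past of $\gamma$, two arms of $\Lambda$, and a closed arm in the hole. If (N1) fails, there are two more open arms. If (N2) fails, there are four open arms and two closed arms, the latter separating the two clusters. Both cases are excluded by (P2).

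For (N3), split the annulus into two, each satisfying (P2). An open cluster of the interior of $\Lambda$ is adjacent to at most one site of $\Lambda$. In a subannulus not containing that site, we again get four open and two closed arms.
\end{proof}

\subsection{Traps}

\begin{dfn}
Let $z$ be a regular box. Let $p,q\in\Lambda$ be distinct, and let $k$ satisfy $E_k\cap\Lambda=\emptyset$. Let $K$ be the set of sites joined to $\gamma_k$ by open paths avoiding $(E_k\setminus\{\gamma_k\})\cup\{p,q\}$. We call $(k,\{p,q\})$ a \emph{trap in $z$}, with \emph{body} $K$, if $K\subset z^\circ$ and $K\cap\Lambda\ne\emptyset$.
\end{dfn}

In a trap, $I=K\cap\Lambda$ is one of the two arcs of $\Lambda\setminus\{p,q\}$. The other arc $J$ leaves $z$. The path $\gamma$ must leave $K$ at $p$ or $q$, so $S\neq0$ and $v\in I\cup\{p,q\}\subset z$.

\begin{lem}\label{largest}
If $z$ contains a trap, then it contains a unique \emph{largest} trap, whose time $k$ is minimal and whose body contains the bodies of all other traps.
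\end{lem}

\begin{proof}
Take traps $(k,\{p,q\})$ and $(k',\{p',q'\})$ with $k\le k'$. All open sites examined between these times lie in $K$. Hence $K\cup K'$ is connected, and its open neighbours outside $E_k$ are among $p,q,p',q'$.

A path in $K'$ from $\gamma_{k'}$ to $I'$ either stays in $K$ or passes through $p$ or $q$. In both cases $I\cup I'$ is an arc. Each of $p,q,p',q'$ lies in this arc or is one of its two neighbours along $\Lambda$. These two neighbours define a trap at time $k$ with body $K\cup K'$.
\end{proof}

For the largest trap, put $u=\gamma_k$. Let $O$ be the set of sites joined to the complement of $z^\circ$ by open paths avoiding $E_k\cup\{p,q\}$, including paths of length zero. Define
\begin{equation}\label{defQ}
U=z^\circ\setminus\big(E_k\cup\{p,q\}\cup O\cup\partial O\big),
\qquad Q=\text{the component of $U$ containing $I$}.
\end{equation}
Then $K\setminus\{u\}\subset U$, and every open site of $\partial Q$ lies in $E_k\cup\{p,q\}$. We call $u,p,q$ the \emph{terminals}.

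Since $J\subset O$, (D1) shows that the complement of $U$ is connected, and stays connected when any one terminal is removed. Therefore the hexagons of $Q$ form a Jordan domain, and each terminal meets its boundary in a single arc.

\begin{prop}\label{exist}
For every $\theta>0$ and all large $j$ there is $s>0$ with the following property. For small $\delta$, with probability at least $1-\theta$, either $S=0$, or the box $z$ of level $j$ containing $v$ is regular, contains a trap, and satisfies $B(v,s)\subset Q$.
\end{prop}

\begin{proof}
Choose successively $\rho_1\gg\rho_2\gg\dots\gg\rho_8$. By Lemma \ref{bulk} and the random translation of the grid, we may assume that $z$ is regular and $B(v,2\rho_1)\subset z$. We may also assume (N1)--(N3) for each pair $(r,R)=(\rho_{l+1},\rho_l)$.

Let $\tau$ be the first $k$ such that $\dist(\gamma_k,\partial D)>\rho_3$ and some lattice path of diameter at most $2\rho_6$, avoiding $E_k\setminus\{\gamma_k\}$, joins $\gamma_k$ to $\Lambda$. By (N1),
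\begin{equation}\label{early}
\gamma[0,\tau]\cap B(v,\rho_7)=\emptyset.
\end{equation}
Write $y=\gamma_\tau$.

\medskip\noindent\emph{Step 1: circuits around $y$.}
We claim that, with high probability, each of $A(y;\rho_5,\rho_4)$ and $A(y;2\rho_4,\rho_3/2)$ contains a circuit whose sites outside $E_\tau\cup\overline\Lambda$ are closed.

Consider a possible value $\lambda$ of $\Lambda$ and a possible history $h$ up to $\tau$, with examined set $E$ and last site $y$. Let $H(h,\lambda)$ be the event that the search begins with $h$, and that $\lambda$ is open and is the innermost cycle around $w$ in its cluster within $\overline\lambda$. This event depends only on the data on $E\cup\overline\lambda$. Condition on it, and use auxiliary states there. Let $L$ be the event that an open path avoiding $E\setminus\{y\}$ joins $y$ to $\lambda$. Let $L_0$ be the event that this happens within $B(y,\rho_5)$.

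If $L$ occurs and $A(y;2\rho_6,\rho_5)$ contains an open circuit, then $L_0$ occurs. To see this, note that the component of $y$ in the domain with $E\setminus\{y\}$ removed is simply connected, and the circuit meets it in crosscuts. By the definition of $\tau$, some point of $\lambda$ is on the same side of all these crosscuts as $y$. Follow an open path from $y$ to $\lambda$. If it reaches a crosscut meeting $\lambda$, continue along that crosscut to $\lambda$. If it crosses any other crosscut, it must come back through it, and we replace this excursion by a piece of the crosscut.

Harris' inequality and (P1) now give $P(L\setminus L_0)\le\epsilon P(L)$, where $\epsilon$ is as small as we wish. The event $L_0$ is independent of the two closed circuits. So the conditional probability that $L$ occurs and one of them is missing is at most $2\epsilon P(L)$.

Finally, the events $H(h,\lambda)\cap L$ are disjoint. On such an event $\lambda=\Lambda$. By (D2), $y$ stays on the stack until $\lambda$ is examined or the search ends, so no later history can qualify. Summing over $(h,\lambda)$ proves the claim.

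\medskip\noindent\emph{Step 2: a trap at time $\tau$.}
After time $\tau$, the path cannot cross the inner circuit before meeting $\Lambda$. Hence $|v-y|\le\rho_4$. Let $\sigma$ be the outer circuit. Let $K_1$ be the open cluster of $y$ strictly inside $\sigma$, with $E_\tau\setminus\{y\}$ removed. It contains $v$.

By (N1), the sites of $\Lambda$ in $K_1\cup\partial K_1$ lie on an arc within $B(v,\rho_2)$. Let $p,q$ be the extreme ones, and let $I$ be the arc strictly between them. Both $p$ and $q$ lie on $\sigma$, so they are at distance at least $\rho_4$ from $v$.

Take a simple path from $p$ to $q$ through $K_1$. It does not go inside $\Lambda$. Each site of $I\setminus K_1$ is bypassed by an excursion of this path outside $\Lambda$. The excursion and the bypassed arc form a cycle in $B(v,\rho_2)$, which encloses the outer side of that arc.

Thus an open path from $y$ avoiding $(E_\tau\setminus\{y\})\cup\{p,q\}$ can reach only $K_1$, $I$, the interiors of these cycles, and clusters inside $\Lambda$ attached to $I$. By (N3), these last clusters lie in $B(v,\rho_1)$. So $(\tau,\{p,q\})$ is a trap in $z$.

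\medskip\noindent\emph{Step 3: the ball around $v$.}
Now let $(k,\{p,q\})$ be the largest trap. By \eqref{early}, Step 2 and (N1), the ball $B(v,\rho_7)$ avoids $\gamma[0,k]\cup\{p,q\}$. By (D1), the open cluster of $v$ in this ball lies in $K\setminus\{u\}$.

Every open site of $E_k\cup O$ has an open path to the outside of the ball. By (N2), none of them lies in $B(v,\rho_8)$. All other sites removed from $z^\circ$ in \eqref{defQ} are adjacent to such sites. Hence $B(v,\rho_8/2)\subset Q$.
\end{proof}

\subsection{Resampling the largest trap}

Fix a level $j$, and suppose that the box $z$ containing $v$ has a trap. The \emph{frame} records the grid, the box $z$, its largest trap, the set $Q$, the states off $Q$, and the orderings off $Q\cup\{u\}$. The remaining data are the \emph{filling}.

For a frame $\ff$, let $W_\ff$ be the probability of its grid and its recorded data. Let $P_\ff$ be the product law of the filling. Let $\cC$ be the event that some open cluster of $Q$ is adjacent to all three terminals. Every filling that produces $\ff$ belongs to $\cC$. Call a filling \emph{admissible} if it belongs to $\cC$ and only one open cluster of $Q$ is adjacent to both $p$ and $q$.

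\begin{lem}\label{frame}
Every admissible filling of $\ff$ produces the frame $\ff$. Consequently,
\begin{equation}\label{framebound}
2^{-6}\,W_\ff P_\ff(\cC)\le P(\text{the frame is }\ff)\le W_\ff P_\ff(\cC).
\end{equation}
\end{lem}

\begin{proof}
Compare an admissible filling with an old filling that produces $\ff$. By (D2), the history up to $u$ is unchanged. After its last visit to $\{p,q\}$, the old path avoids $Q$. So $u$ is still joined to $b$ by unexamined open sites, and $\gamma[0,k]$ is unchanged. By Lemma \ref{change}, the new rim consists of $J$ and a path through $Q$. Admissibility connects this path to $u$ in $Q$. Thus $(k,\{p,q\})$ is still a trap.

Let $(k',\{p',q'\})$ be the new largest trap, with body $K'$. Then $k'\le k$ and $p',q'\in J\cup\{p,q\}$. Every open site of $\partial Q$ lies in $E_{k'}\cup K'\cup\{p',q'\}$. Therefore, in the old configuration, the body defined by $(k',\{p',q'\})$ is contained in $K'\cup Q\subset z^\circ$. It also contains the old body $K$. By maximality, $k'=k$ and $\{p',q'\}=\{p,q\}$. The sets $O$ and $Q$ are then unchanged as well.

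A filling in $\cC$ that is not admissible contains disjoint witnesses for $\cC$ and for a connection from $p$ to $q$ through $Q$. Such a connection has probability at most $1-2^{-6}$. The BK inequality gives the lower bound in \eqref{framebound}.
\end{proof}

\section{Fairness of the side}

Let $\cF_j$ be generated by the grid, the event $\{S\ne0\}$ and, on this event, the box of level $j$ containing $v$ together with all data outside it. These $\sigma$-fields increase with $j$. Put
\[
Y_j=E[S\mid\cF_j].
\]
The goal of this section is to show that $Y_j\to0$ as $\delta\to0$, for each fixed $j$.

\subsection{Symmetric junctions}

Let $z$ be a box of level $i$. Let $z^-\subset z\subset z^+\subset z^{++}$ be concentric regular boxes, each with twice the side of the previous one. Suppose that three open sites $c_1,c_2,c_3$ of $A=z^+\setminus z$ meet every open crossing of $A$. Let $N$ consist of $z$ and the sites of $A$ joined to $\partial z$ by open paths in $A\setminus\{c_1,c_2,c_3\}$. The open sites of $\partial N$ are among the $c_m$.

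We define a local experiment. Keep the data on $A$ and sample the data on $z$. Let $I^*$ be the leftmost open path from $c_2$ to $c_3$ through $N$. This means that any other such path, followed by the reversal of $I^*$, has nonnegative winding number around every point. Let $\gamma^*$ be the search path from $c_1$ to $\{c_2,c_3\}$ through $N$.

Let $\cL$ be the event that both paths exist and that $\gamma^*$ first meets $I^*$ in $z$. At that site, the left side of $I^*$ lies on the left or on the right of $\gamma^*$. Put $S^*=+1$ or $-1$ accordingly, and set
\[
\psi=E[S^*\mid\cL],
\]
with $\psi=0$ if $\cL$ is impossible. The number $\psi$ depends only on the data on $A$ and on $(c_1,c_2,c_3)$. It changes sign when we reflect these and exchange the labels $2$ and $3$.

\begin{lem}\label{local}
Consider a configuration with $v\in z$ and with sites $c_m$ as above. Label them so that $\gamma$ reaches $v$ via $c_1$, and so that $\Lambda$, oriented counterclockwise, runs from $c_2$ via $v$ to $c_3$. If all viable neighbours of $c_1$ lie in $N$, then $Y_i=\psi$.
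\end{lem}

\begin{proof}
The three open arms at $v$ leave $N$ at distinct sites $c_m$, so the labelling makes sense. Fix the data off $z$. On either of the events $\{v\in z\}$ and $\cL$, an open cluster of $N$ is adjacent to all three $c_m$. Consider any data on $z$ with this property.

Before the path reaches one of the $c_m$, viability does not depend on these data. By (D3), the path up to $c_1$ is always the same. The sites $c_2,c_3$ are joined to each other by the outer arc $J$ of the original rim. One of them is joined to $b$ by the final part of the original path. These connections avoid $N$ and the path up to $c_1$.

It follows that the neighbours of $c_1$ outside $N$ remain nonviable. Also, a site of $N$ is viable exactly when it can be joined in $N$ to $\{c_2,c_3\}$ avoiding the path so far. Thus $\gamma$ continues as $\gamma^*$. By Lemma \ref{change}, the rim consists of $J$ and $I^*$. Hence $\{v\in z\}=\cL$, and $S=S^*$ on this event.
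\end{proof}

Fix six separated straight strips from $z^-$ to the boundary of $z^{++}$, with widths proportional to the side of $z$. Three of them, $R_1,R_2,R_3$, alternate with the other three, $R_1',R_2',R_3'$. We choose them so that the reflection preserves the family, fixes $R_1$, and exchanges $R_2$ and $R_3$. We number them so that a path from $R_2$ through $z^-$ to $R_3$ has $R_1$ on its right. Let $F$ be the following event.
\begin{itemize}
\item[(F1)] Each $R_m$ has a lengthwise open crossing, and these three crossings are joined by open paths in $z^-$. Each $R_m'$ has a lengthwise closed crossing.
\item[(F2)] Each of $z^+\setminus z$ and $z\setminus z^-$ contains a circuit which is closed except for three sites.
\end{itemize}
On $F$, each circuit has one exceptional site in each $R_m$. Let $F^\pm$ be the event that $F$ occurs and that $\pm\psi\ge0$ for some choice of the outer circuit, with exceptional sites $c_m\in R_m$.

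\begin{lem}\label{junction}
There is a universal $c>0$ such that $P(F^\pm)\ge c$ whenever $z$ has sufficiently many sites.
\end{lem}

\begin{proof}
The reflection exchanges $F^+$ and $F^-$, and their union is $F$. So it suffices to bound $P(F)$. Let $t$ be the side of $z$. In the middle of the intersection of each $R_m$ with each of the two annuli, fix a ball whose radius is a small multiple of $t$. Let $X$ count the choices of one site from each of the six balls for which $F$ holds with these as the exceptional sites.

Each exceptional site has four alternating arms. Conversely, arms with prescribed corridors can be completed to the required paths and circuits by RSW. Thus (P4) gives
\[
E[X]\ge c\big((t/\delta)^2\alpha_4(\delta,t)\big)^6.
\]
Two sites at distance $r$ in one ball both have four arms with probability at most $C\alpha_4(\delta,r)\alpha_4(\delta,t)$. Since $\frac54<2$, summation gives $E[X^2]\le C\,E[X]^2$. Hence $P(X>0)\ge c$.
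\end{proof}

\subsection{Inserting a junction into a frame}

Fix a frame $\ff$, and mark one boundary point of $Q$ on each terminal. Let $\varphi$ be a conformal map from the unit disc $\mathbb D$ onto $Q$ which sends the cube roots of unity $\zeta_1,\zeta_2,\zeta_3$ to the marked points. The \emph{width} of the frame is the distance $t$ from $\varphi(0)$ to the boundary of $Q$. Wide frames accommodate a junction with a probability that does not depend on their shape.

\begin{lem}\label{wide}
There is a universal $c>0$ with the following property. Let $t_0>0$, and let $\delta$ be small depending on $t_0$. For every frame of width $t\ge t_0$ there is a grid box $z\subset Q$, of some level $i$ and of side at least $ct$, such that for each sign
\[
P_\ff\big(\text{the filling is admissible},\ v\in z,\ \pm Y_i\ge0\big)\ge c\,P_\ff(\cC).
\]
\end{lem}

\begin{proof}
By Beurling's estimate, the preimages of hexagons under $\varphi$ have diameter $O((\delta/t)^{1/2})$. Let $A_m$ be the event that an open path in $Q$ joins the terminal at $\zeta_m$ to the image of $\{|\zeta-\zeta_m|=\frac1{10}\}$. These events are independent, and
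\begin{equation}\label{three}
P_\ff(\cC)\le P_\ff(A_1)P_\ff(A_2)P_\ff(A_3).
\end{equation}
Choose a grid box $z$ containing $\varphi(0)$, with side comparable to $t$ and with $z^{++}\subset\varphi(\frac1{10}\mathbb D)$. For a small universal $\varrho$, let $G$ be the event that $A_1,A_2,A_3$ occur together with the following paths.
\begin{itemize}
\item For each $m$, an open crosscut of $Q$ separates the two ends of $\varphi(\{\varrho<|\zeta-\zeta_m|<\frac1{10}\})$. A closed crosscut does the same at $-\zeta_m$.
\item Six paths run in disjoint tubes outside $z^+$. Each contains a transversal crossing of one of the strips, and ends by following the image of the radius to one of the points $\pm\zeta_m$ until $|\zeta|=1-\varrho/2$. The paths from $R_1,R_2,R_3$ are open and lead towards the terminals, with $R_1$ matched to $u$. The other three are closed.
\end{itemize}
By Koebe's distortion theorem, the tubes can be taken of width at least $ct$ and length at most $Ct$. The open and the closed requirements concern disjoint sets of sites. By (P1), Harris' inequality and \eqref{three}, we get $P_\ff(G)\ge cP_\ff(\cC)$.

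Given the data on $z^+$, the event $F^\pm$ is the intersection of an increasing event in the open strips and a decreasing event in the closed strips. Harris' inequality and Lemma \ref{junction} give
\[
P_\ff(F^\pm\cap G)\ge P_\ff(F^\pm)P_\ff(G)\ge cP_\ff(\cC).
\]
On this event, one open cluster is adjacent to all three terminals. At the cost of a factor $\frac16$, require that the first neighbour in $\pi_u$ belongs to this cluster.

The three closed arms divide $Q\setminus z^-$ into sectors, each with one terminal. An open path between two terminals must reach $z^-$, so it passes through the exceptional sites of both circuits in their sectors. In particular, the filling is admissible.

After $u$, the path $\gamma$ stays in $Q$ until it reaches $p$ or $q$. It enters the inner circuit from the sector of $u$. The new rim passes through the other two exceptional sites of that circuit, and cannot go beyond the circuit into the sector of $u$. So $v$ lies on or inside the inner circuit, and $v\in z$.

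Finally, any continuation from $c_1$ to $b$ must reach $z^-$. Before reaching $z$, it stays in the sector of $u$, and it cannot leave $z^+$ because it could not cross the outer circuit again. Thus all viable neighbours of $c_1$ lie in $N$. Since $\gamma$ reaches $\Lambda$ from outside, the numbering of the strips agrees with Lemma \ref{local}. That lemma gives $Y_i=\psi$.
\end{proof}

The next lemma allows us to neglect narrow frames.

\begin{lem}\label{narrow}
For $s,\theta>0$ there is $t_0>0$ such that, for small $\delta$, every frame of width less than $t_0$ satisfies
\[
P\big(\text{the frame is }\ff,\ B(v,s)\subset Q\big)\le\theta\,P(\text{the frame is }\ff).
\]
\end{lem}

\begin{proof}
For $x$ with $B(x,s/2)\subset Q$, let $T_x$ be the event that some site of $B(x,s/4)$ has open paths in $Q$ to the three terminals, disjoint apart from their starting point. The event in the lemma implies $T_x$ for one of $O(s^{-2})$ fixed points $x$.

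For a universal $M$, the radii of $\mathbb D$ whose images have diameter greater than $Mt$ form a set of angular measure less than $\pi/4$; see \cite[Chapter 4]{Pom}. Choose two other radii bounding a sector of angle less than $\pi/2$ which contains $\varphi^{-1}(x)$. Their images form a crosscut of diameter at most $2Mt_0$. For small $t_0$, it separates $B(x,s/4)$ from at least two marked points. Let $y$ be one of its endpoints, and put $r=\sqrt{st_0}$.

Use auxiliary states off $Q$. By Harris' inequality, the probability that $\cC$ occurs and $A(y;4Mt_0,r)$ has no open circuit is at most $C(t_0/s)^cP_\ff(\cC)$.

Suppose that $T_x$ occurs and such a circuit exists. One of its arcs in $Q$ separates $B(x,s/4)$ from the short crosscut. Two of the three paths meet this arc. We may therefore delete the initial part of one of them, up to the arc, and still have a witness for $\cC$. The deleted part crosses $A(y;2r,s/5)$. By the BK inequality and (P1),
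\[
P_\ff(T_x)\le C(t_0/s)^cP_\ff(\cC).
\]
Sum over $x$, apply \eqref{framebound}, and take $t_0$ small.
\end{proof}

\subsection{The martingale argument}

\begin{prop}\label{return}
There is a universal $c>0$ with the following property. For every $j$ and $\theta>0$ there is $j'$ such that, for small $\delta$, for each sign, and for every $G\in\cF_j$ contained in $\{S\neq0\}$,
\[
P\big(G\cap\{\pm Y_i\ge0\text{ for some }j\le i\le j'\}\big)\ge cP(G)-\theta.
\]
\end{prop}

\begin{proof}
We may increase $j$ so that Proposition \ref{exist} applies. The frame at level $j$ determines whether $G$ occurs. By Proposition \ref{exist} and Lemma \ref{narrow}, there is $t_0$ such that the frames in $G$ of width at least $t_0$ have total probability at least $P(G)-\theta$.

Given any of these frames, Lemmas \ref{frame} and \ref{wide} show that $\pm Y_i\ge0$ with conditional probability at least $c$. Here $i\ge j$, and $i$ is bounded in terms of $t_0$. Summing over the frames completes the proof.
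\end{proof}

\begin{thm}\label{fair}
For every $w\in D$ and every $j$, we have $E[Y_j^2]\to0$ as $\delta\to0$.
\end{thm}

\begin{proof}
From any sequence of meshes, extract a subsequence along which $m_j=\lim E[Y_j^2]$ exists for all $j$. The numbers $m_j$ increase to a limit $m\le1$.

Fix $\epsilon>0$. Apply Proposition \ref{return} to $\{Y_j\ge\epsilon\}$ with the negative sign, and to $\{Y_j\le-\epsilon\}$ with the positive sign. By Doob's inequality,
\[
cP(|Y_j|\ge\epsilon)-2\theta
\le P\Big(\max_{j\le i\le j'}|Y_i-Y_j|\ge\epsilon\Big)
\le\frac{E[Y_{j'}^2]-E[Y_j^2]}{\epsilon^2}.
\]
Let $\delta\to0$ and then $\theta\to0$. Since $|Y_j|\le1$, we obtain
\[
m_j\le\epsilon^2+\frac{m-m_j}{c\epsilon^2}.
\]
Letting $j\to\infty$ gives $m\le\epsilon^2$. Hence $m=0$.
\end{proof}

\section{Convergence of the search path}

We now pass from one hole to all macroscopic holes, and then identify the path.

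\subsection{The joint law of the signs}

If $\gamma$ visits a neighbour of a hole, give the hole the sign $+1$ or $-1$ according as it lies on the left or on the right. Give all other holes independent fair signs. Let $\sigma_i^\delta$ be the sign of the hole with boundary $\ell_i^\delta$.

\begin{prop}\label{signs}
The family $(\ell_i^\delta,\sigma_i^\delta)_{i\ge1}$ converges in law to the corresponding family for a $\CLE_6$ with independent fair signs. Here loops are compared in the Hausdorff distance.
\end{prop}

\begin{proof}
Let $T$ be a nonempty finite set of indices. Let $f$ be a bounded continuous function of finitely many loops and of the record of which ones coincide. Assume that $f$ vanishes unless the loops indexed by $T$ are distinct. It suffices to prove
\begin{equation}\label{product}
E\Big[f\prod_{i\in T}\sigma_i^\delta\Big]\to0.
\end{equation}
The event that one of these holes is not touched contributes zero. Otherwise, let $v_i$ be their first contact points.

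With high probability these points are at a positive distance from each other, uniformly in $\delta$. Indeed, suppose that two of them are close. Around them there are two closed arms, one in each hole, and an arm of $\gamma$ that avoids both rims. Each of the three sectors between these arms contains an arm of a rim. This gives six arms, so Lemma \ref{bulk} and (P2) apply.

Splitting according to the last hole touched, the expectation in \eqref{product} equals $\sum_{i\in T}E[\Phi_iS(w_i)]+o(1)$, where
\[
\Phi_i=f\prod_{l\in T\setminus\{i\}}S(w_l)\,\mathbf 1\{v_l\text{ precedes }v_i\}.
\]
Fix $i$, and take $w=w_i$ and $v=v_i$. We show that $\Phi_i$ is almost $\cF_j$-measurable on $\{S\ne0\}$.

Choose $R$ so small that, with high probability, the earlier contacts and the steps following them occur before $\gamma$ enters $B(v,3R)$. This is possible by (N1) and the previous observation. Choose $r$ as in (N2). Choose $j$ so that the box $z$ containing $v$, with its neighbours, lies in $B(v,r)$. Let $\widehat\omega$ be obtained by opening all of $z$.

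By (N2), an $\widehat\omega$-open path between sites outside $B(v,R)$ can be rerouted inside this ball to become $\omega$-open. By duality in the ball, an $\omega$-closed path between such sites can be rerouted to avoid $z$. Thus the open and closed clusters of the two configurations agree outside the ball, and the loops differ by $O(R)$. By (D3), the two search paths agree until they come within one step of the ball.

Consequently $z$, $\widehat\omega$ and the orderings off $z$ determine $\Phi_i$, up to an error that is arbitrarily small in $L^1$ on $\{S\ne0\}$. For a bounded $\cF_j$-measurable $\widehat\Phi$, Theorem \ref{fair} gives $E[\widehat\Phi S]=E[\widehat\Phi Y_j]\to0$. This proves \eqref{product}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Use Proposition \ref{signs} to couple the models so that the loops and their signs converge. Let $\eta$ be the interface of Theorem \ref{cle}. We prove that $\gamma_\delta\to\eta$ in probability.

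Suppose that two limiting loops touch at $x$. By (P3), $x\in D$. With probability tending to one, the two holes have a common open neighbour near $x$. Otherwise there would be two closed arms, with two open arms in each sector between them, contrary to (P2). Likewise, by (P3), if a limiting loop touches $\partial D$ at $x$, then its hole is adjacent to $C_\delta$ near $x$.

Take $\eta^\pm$ in the $\epsilon$-neighbourhood of $\eta$, as in Theorem \ref{cle}. With probability tending to one, they have discrete counterparts $\eta_\delta^\pm$ in the $2\epsilon$-neighbourhood. These follow the boundaries of the corresponding holes and the arcs of $C_\delta$, and pass from one piece to the next at common neighbours.

We claim that $\eta_\delta^+$ lies on or to the left of $\gamma_\delta$. This holds for the left arc of $C_\delta$. Suppose that a positive hole is adjacent to a site $x$ on or to the left of $\gamma_\delta$. If $x\in\gamma_\delta$, the hole is touched, and its sign says that it is on the left. If $x\notin\gamma_\delta$, the hole is on the same side as $x$. Induction along $\eta_\delta^+$ proves the claim. In the same way, $\eta_\delta^-$ lies on or to the right of $\gamma_\delta$.

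Hence the closed curve formed by $\eta_\delta^+$ and the reversal of $\eta_\delta^-$ passes through or winds around every point of $\gamma_\delta$. So $\gamma_\delta$ lies in the $2\epsilon$-neighbourhood of $\eta$ with its bounded complementary components filled in. A simple arc does not separate the plane, so these filled neighbourhoods shrink to $\eta$ as $\epsilon\to0$. Since $\gamma_\delta$ connects $a$ to $b$, it converges to $\eta$ in the Hausdorff distance.

If uniform convergence modulo reparametrization failed, $\gamma_\delta$ would traverse a shrinking neighbourhood of some nontrivial subarc of $\eta$ at least three times. An intermediate point of this subarc lying in $D$ would then have six disjoint open arms. This is excluded by (P2). The dimension of $\eta$ was identified in Section 2.3, and the proof is complete. \qed

\begin{rem}
We used only two properties of the common law of the orderings $\pi_x$. It is invariant under the reflection of Section 1.4, and every neighbour has a positive probability of coming first. Theorem \ref{main} therefore holds, with the same limit, for every law with these properties.
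\end{rem}

\begin{rem}
For critical random-cluster models whose loops converge to $\CLE_{\kappa'}$ with $\kappa'\in(4,8)$, the same picture predicts the limit $\SLE_\kappa(\frac{\kappa-6}2;\frac{\kappa-6}2)$, where $\kappa=16/\kappa'$. Its dimension $1+\kappa/8$ agrees with the formula of \cite{SDL}. Our proof uses independence of the sites and does not cover these models.
\end{rem}

\end{document}
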